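\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{fullpage}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\renewcommand{\P}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\fg}{\mathfrak g}
\newcommand{\eps}{\varepsilon}
\newcommand{\ord}{\operatorname{ord}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\demo}{\noindent {\sc Proof.}\;}

\begin{document}
\title{On the value distribution of sums of compositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\parbox{15.5cm}{\small
{\sc Abstract:} Let $\sigma$ be a general polynomial of degree $r$, and let
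$f_1,\dots,f_k$ be distinct nonconstant meromorphic functions. We prove a
second main theorem for the sums $\lambda_0+\sum\lambda_i\,\sigma(f_i)$,
in which the characteristic function has coefficient $r-O_k(\log^6 r)$.
This is asymptotically sharp, and the $\lambda_i$ may themselves be
meromorphic. For large $r$, we deduce a classification of the meromorphic
curves on the hypersurfaces $\sum\lambda_i\,\sigma(x_i)=\text{const}$, and
hence the Green--Griffiths--Lang conjecture for them. The theorem also
holds for polynomials $\sigma$ in several variables, and over function
fields of curves.}

\bigskip

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}
Let $f_1,\dots,f_k$ be nonzero meromorphic functions on $\C$, no two of
which are proportional. A classical application of Cartan's second main
theorem shows that
\[ f_1^r,\ \dots,\ f_k^r \]
are linearly independent as soon as $r>k(k-2)$; see Green~\cite{Green}, and
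Newman and Slater~\cite{NS} for the case of polynomials. In geometric
terms, the equation of a Fermat hypersurface of large degree can be solved
by meromorphic functions only if its terms cancel in proportional groups.

The proof rests on the fact that the Wronskian of the $f_i^r$ is divisible
by a high power of each $f_i$. Nothing of the kind remains if $z^r$ is
replaced by a general polynomial $\sigma(z)$ of degree $r$. Nevertheless,
the conjecture of Green, Griffiths and Lang~\cite{GG,Lang} predicts that,
for $k\ge3$ and large $r$, the nonconstant meromorphic curves on
\begin{equation}
\lambda_0+\lambda_1\,\sigma(x_1)+\dots+\lambda_k\,\sigma(x_k)=0
\label{eq.Y} \end{equation}
lie in a proper subvariety. Our first result confirms this.

\begin{Theorem} \sl
There is an absolute constant $c$ such that, for
$r\ge c\,k^{11}(\log 2k)^6$, the polynomials $\sigma$ in a nonempty
Zariski open subset of $\C[z]_{\le r}$ have the following property. For
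all pairwise distinct nonconstant meromorphic functions $f_1,\dots,f_k$
on $\C$, the functions
\[ 1,\ \sigma(f_1),\ \dots,\ \sigma(f_k) \]
are linearly independent over $\C$.
\label{Theorem.indep} \end{Theorem}

The proof, and the resulting list of curves on~(\ref{eq.Y}), will be found
in \S\ref{section.applications}. Notice that a single open set serves for
all values of the $\lambda_i$, including those which make the hypersurface
singular.

\subsection{}
The case $k=2$ belongs to the theory of uniqueness polynomials
(see~\cite{Fujimoto}). For arbitrary $k$ and \emph{polynomials} $f_i$, the
independence of the $\sigma(f_i)$ was conjectured by Kohn, Marchetti,
Massarenti and Mella~\cite[Conjecture~1.2]{KMMM}, who proved a version in
which the bound on $r$ depends on the degrees of the $f_i$. Chang and
Hendi~\cite{ChangHendi} obtained a bound independent of these degrees,
with an open set which still depends on them. Our concern here is with
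meromorphic functions, and with the finer question of how often a linear
combination of the $\sigma(f_i)$ must vanish.

\subsection{} \label{section.main}
It costs no more to let $\sigma$ have $n$ variables. Let $\cP_r$ be the
space of polynomials of degree at most $r$ in $z=(z_1,\dots,z_n)$, and let
each $f_i$ be an $n$-tuple of meromorphic functions. Write $m=kn$. We
denote by $T_f(\rho)$ the characteristic function of the curve
$[1:f_1:\dots:f_k]$ in $\P^m$, and by $T_\lambda(\rho)$ that of
$[1:\lambda_0:\dots:\lambda_k]$. The function $N_q(\rho,\Phi)$ counts the
zeros of $\Phi$, with multiplicities truncated at $q$ (see
\S\ref{section.places}).

Fix positive integers $q,e$ such that
\begin{equation}
\binom{e+q+1}{e}\ \ge\ 3\,(r+1)^m,
\label{eq.qe} \end{equation}
and let
\[ \mu=m\,(q+1), \qquad L=21\,\mu^5e. \]

\begin{Theorem} \sl
There is a nonempty Zariski open set $U\subseteq\cP_r$, defined over $\Q$,
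with the following property. Let $\sigma\in U$, let $f_1,\dots,f_k$ be
pairwise distinct nonconstant $n$-tuples of meromorphic functions on $\C$,
and let $\lambda_0,\dots,\lambda_k$ be meromorphic functions with
$\lambda_1\cdots\lambda_k\not\equiv0$. If
\[ \Phi=\lambda_0+\lambda_1\,\sigma(f_1)+\dots+\lambda_k\,\sigma(f_k) \]
is not identically zero, then
\[ (r-L)\,T_f(\rho)\ \le\ N_q(\rho,\Phi)+L\,T_\lambda(\rho) \]
for all $\rho\ge1$ outside a set of finite measure.
\label{Theorem.SMT} \end{Theorem}

This is proved in \S\ref{section.SMT}. There are two useful ways of
satisfying~(\ref{eq.qe}). Since $\binom{2q+1}{q}\ge2^q$, we may take
\begin{equation}
q=e=\lceil m\log_2(r+1)\rceil+2, \qquad\text{which gives}\quad
L=O(m^{11}\log^6r).
\label{choice.log} \end{equation}
If one prefers to truncate at the dimension, as in Cartan's theorem, then
the inequality $\binom{e+m+1}{e}\ge e^{m+1}/(m+1)!$ allows the choice
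\begin{equation}
q=m, \qquad\text{with}\quad L=O_m(r^{m/(m+1)}).
\label{choice.dim} \end{equation}
By the first main theorem, $N_q(\rho,\Phi)\le r\,T_f+T_\lambda+O(1)$.
Hence the coefficient $r-L$ is asymptotically the best possible in either
case.

\subsection{}
The case $k=1$ concerns a general hypersurface $D\subset\P^n$ of degree
$r$. A conjecture of Griffiths~\cite{Griffiths} bounds the defect of an
algebraically nondegenerate entire curve along $D$ by $(n+1)/r$. The
closest results known to us are those of Huynh, Vu and Xie~\cite{HVX} and
of Brotbek and Deng~\cite{BD}. For general $D$ of large degree, they bound
the characteristic function by the counting function truncated at level
one, which gives the bound $1-1/r$ for the defect. In
\S\ref{section.hypersurface} we obtain $O_n(\log^6r/r)$. An analogue of
Theorem~\ref{Theorem.SMT} for algebraic curves of any genus is given in
\S\ref{section.ff}.

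We do not reach the constant $n+1$ of Griffiths, nor truncation at level
one. No attempt has been made to optimise the exponents in $L$.

\subsection{}
The proof has three steps. In \S\ref{section.aux}, a dimension count in the
manner of Siegel's lemma shows that $\Phi$ satisfies algebraic differential
equations whose degree is much smaller than $r$. In \S\ref{section.fields}
we differentiate these equations until their constant terms no longer
vanish. This uses the method of slanted vector fields, which is due to
Siu~\cite{Siu} (following Voisin~\cite{Voisin}), and was developed by
P\u{a}un~\cite{Paun} and Merker~\cite{Merker}. The last step is a form of
the lemma of A.~Z.~Mohon'ko and V.~D.~Mohon'ko
(see~\cite[\S9.2]{Laine}), by which a solution of such an equation cannot
often be close to zero. The point to observe is that our equations have
small degree in the $f_i$ as well as in their derivatives. For this reason
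few differentiations are needed at \emph{every} admissible point, and no
unknown exceptional locus appears.

\section{Preliminaries}
We recall what is needed from Nevanlinna theory, which amounts to Jensen's
formula and the lemma on the logarithmic derivative. A standard reference
is~\cite[Ch.~1--3]{Hayman}.

\subsection{Places} \label{section.places}
Each point $t\in\C$ gives two ways of measuring a meromorphic function
$\varphi$, namely
\[ |\varphi|=|\varphi(t)| \qquad\text{and}\qquad
|\varphi|=\exp(-\ord_t\varphi). \]
We call these the ordinary and the ultrametric place at $t$. Suppose that
$w$ is a function of the place, with respective values $w(t)$ and $w_t$.
For $\rho\ge1$, let
\[ I_\rho(w)=\frac1{2\pi}\int_0^{2\pi}w(\rho\exp(i\theta))\,d\theta
+\sum_{0<|t|<\rho}w_t\,\log\frac{\rho}{|t|}+w_0\log\rho. \]
This is linear and monotone in $w$, and a discrete set of ordinary places
may be ignored. Jensen's formula says that $I_\rho(\log|\varphi|)$ is
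independent of $\rho$ when $\varphi\not\equiv0$.

For a tuple $g=(g_1,\dots,g_l)$ of meromorphic functions, define
\[ \|g\|=\max(1,|g_1|,\dots,|g_l|), \qquad T_g(\rho)=I_\rho(\log\|g\|). \]
Then $T_g(\rho)\to\infty$, unless $g$ is constant. The counting function
$N_q(\rho,\Phi)$ is $I_\rho(w)$, where $w(t)=0$ and
$w_t=\min(q,\max(0,\ord_t\Phi))$.

\subsection{Derivatives}
Let $g^{[q]}$ be the tuple consisting of all derivatives of orders
$0,\dots,q$ of the entries of $g$.

\begin{Lemma} \sl
Assume that $g$ is nonconstant, and that $\Phi\not\equiv0$ is a polynomial
in its entries. Then, as $\rho\to\infty$ outside a set of finite measure,
\[ \begin{aligned}
I_\rho(\log\|g^{[q]}\|) &\le (q+1+o(1))\,T_g(\rho), \\
I_\rho\Big(\log\max_{0\le j\le q}|\Phi^{(j)}|\Big)
&\le N_q(\rho,\Phi)+(q+o(1))\,T_g(\rho).
\end{aligned} \]
\label{lemma.derivatives} \end{Lemma}

\demo At an ultrametric place where $\log\|g\|=a\ge1$, we have
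$\log\|g^{[q]}\|\le a+q\le(q+1)\,a$. If $a=0$, then $\log\|g^{[q]}\|=0$.
At the ordinary places, $\log\|g^{[q]}\|-\log\|g\|$ is bounded by a sum of
terms $\log^+|g_i^{(j)}/g_i|$. Their mean values are $o(T_g)$ by the lemma
on the logarithmic derivative, and the first inequality follows.

By Jensen's formula, the left-hand side of the second is
$I_\rho(w)+O(1)$, where $w=\log\max_j|\Phi^{(j)}/\Phi|$. The ordinary
places contribute $o(T_g)$, because $T_\Phi=O(T_g)$. At a pole of $g$ we
have $w_t\le q\le q\log\|g\|$. At any other point $\Phi$ is holomorphic,
and $w_t\le\min(q,\ord_t\Phi)$. \qed

\subsection{Vector fields}
We identify polynomial vector fields on an affine space with derivations
of its co-ordinate ring.

\begin{Lemma} \sl
Suppose that the vector fields $W_1,W_2,\dots$ span the tangent space at a
point $p$. If some partial derivative of order at most $d$ of a polynomial
$G$ is nonzero at $p$, then so is $W_{i_1}\cdots W_{i_l}\,G$ for some
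$0\le l\le d$ and some indices $i_1,\dots,i_l$.
\label{lemma.span} \end{Lemma}

\demo Near $p$, each co-ordinate vector field is a combination of the $W_i$
with holomorphic coefficients. By the Leibniz rule, each partial derivative
of order at most $d$ is such a combination of the displayed
expressions. \qed

\section{The auxiliary equations} \label{section.aux}

\subsection{}
Here is the model which we should like to imitate. The function
$\Phi=f^r-1$ satisfies
\[ f\,\Phi'-r\,f'\,\Phi-r\,f'=0. \]
The coefficients have small degree in $f$ and $f'$, and the term free of
$\Phi$ is not zero. Hence $\Phi$ and $\Phi'$ cannot both be very small
unless $f'/f$ is, and this forces $\Phi$ to have many zeros. A general
polynomial satisfies no such simple equation, but there is a substitute if
we allow the order and the degree to grow slowly with $r$.

\subsection{The universal sum} \label{section.universal}
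Let $s=(s_\beta)_{|\beta|\le r}$ be co-ordinates on $\cP_r$, so that
$S=\sum s_\beta\,z^\beta$ is the generic polynomial. Introduce
indeterminates
\[ x_{i\alpha}^{(j)}\quad(1\le i\le k,\ 1\le\alpha\le n), \qquad
\lambda_i^{(j)}\quad(0\le i\le k), \qquad\text{for $0\le j\le q$}, \]
which will be collectively denoted by $y$. We omit the superscript when
$j=0$, and write $x_i=(x_{i1},\dots,x_{in})$. Let $\cA=\C[s,y]$. The degree
in $s$ will never matter.

Let $\Delta$ be the formal derivative, which raises superscripts by one.
For $0\le j\le q$, define an $\cA$-linear map
\[ \Lambda_j:\cA[z]\longrightarrow\cA, \qquad
z^\beta\longmapsto\Delta^j\Big(\sum_{i=1}^k\lambda_i\,x_i^\beta\Big). \]
It raises the total degree in $(y,z)$ by at most one. By the chain rule,
\begin{equation}
\Lambda_j(\eta)=\sum_{i=1}^k\ \sum_{|\gamma|\le j}
a_{ji\gamma}\,(\partial_z^\gamma\eta)(x_i),
\label{eq.chain} \end{equation}
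where the $a_{ji\gamma}\in\Z[y]$ have degree at most $q+1$, and involve
neither the $x_{i\alpha}$ nor the $\lambda_0^{(l)}$. In particular,
$\Lambda_j(\eta)=0$ if $\eta$ vanishes to order $q+1$ at each of
$z=x_1,\dots,x_k$. The polynomials
\[ E_j=\lambda_0^{(j)}+\Lambda_j(S) \qquad (0\le j\le q) \]
are the universal expressions for $\Phi,\Phi',\dots,\Phi^{(q)}$.

\subsection{}
Let $\xi$ stand either for $1$, or for one of the $m$ variables
$x_{i\alpha}$. Take new indeterminates $Y=(Y_0,\dots,Y_q)$, and consider the
morphism of $\cA$-algebras
\[ \eps_\xi:\cA[Y]\longrightarrow\cA[\xi^{-1}], \qquad
Y_j\longmapsto E_j/\xi^r. \]

\begin{Proposition} \sl
The kernel of $\eps_\xi$ contains a nonzero polynomial
$G_\xi\in\Q[s,y,Y]$, whose total degree in $(y,Y)$ is at most $4\mu^2e$.
\label{prop.aux} \end{Proposition}

\demo Separate $y$ into the $m$ variables $x=(x_{i\alpha})$, and the
remaining ones $v$. The latter are
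\[ \nu=m\,q+(k+1)(q+1)\le3\mu \]
in number. Let $a=(q+1)\,e$ and $b=\nu\,a$. Consider the polynomials $G$
over the field $\Q(s)$, whose degrees in $Y$, $x$ and $v$ are respectively
at most $e$, $e$ and $b$. They form a vector space of dimension
\begin{equation}
\binom{e+q+1}{e}\binom{e+m}{m}\binom{b+\nu}{\nu}.
\label{dim.source} \end{equation}
Each $E_j$ has degree at most $r$ in $x$, and at most $q+1$ in $v$. Hence
$\xi^{re}\,\eps_\xi(G)$ is a polynomial of degree at most $(r+1)\,e$ in $x$,
and at most $a+b$ in $v$. Such polynomials form a space of dimension
\begin{equation}
\binom{(r+1)\,e+m}{m}\binom{a+b+\nu}{\nu}.
\label{dim.target} \end{equation}
The first factor is at most $(r+1)^m\binom{e+m}{m}$, and the second equals
\[ \binom{b+\nu}{\nu}\prod_{i=1}^{\nu}\Big(1+\frac{a}{b+i}\Big)
\le\binom{b+\nu}{\nu}\Big(1+\frac1\nu\Big)^\nu<3\,\binom{b+\nu}{\nu}. \]
By~(\ref{eq.qe}), the number~(\ref{dim.target}) is smaller
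than~(\ref{dim.source}), so the linear map
$G\mapsto\xi^{re}\,\eps_\xi(G)$ has a nonzero element in its kernel. Clear
its denominators to get $G_\xi$. The total degree is at most
$2e+b\le(2+3\mu^2)\,e\le4\mu^2e$, because $\mu\ge2$. \qed

\subsection{} \label{section.U}
Fix such a polynomial for each of the $m+1$ choices of $\xi$. We define
$U\subseteq\cP_r$ to be the set of those $\sigma$, for which none of the
$G_\xi$ becomes the zero polynomial in $(y,Y)$ when $s$ is specialised to
the coefficients of $\sigma$. It is a nonempty Zariski open set, defined
over $\Q$.

\section{The vector fields} \label{section.fields}

\subsection{}
Throughout this section, assume $r\ge\mu$. Let $\kappa=k\,(q+1)$, so that
$\mu=n\kappa$. A point $p$ of the affine space with co-ordinates $(s,y)$
will be called {\sl admissible}, if the following conditions hold at $p$:
\begin{itemize}
\item the vectors $x_1,\dots,x_k\in\C^n$ are pairwise distinct;
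\item the vectors $x_1^{(1)},\dots,x_k^{(1)}$ are nonzero;
\item the numbers $\lambda_1,\dots,\lambda_k$ and $E_0$ are nonzero.
\end{itemize}
Fix an admissible point $p$, and a choice of $\xi$ with $\xi(p)\neq0$. We
will write $(p,0)$ for the point above $p$ with $Y=0$.

\subsection{An interpolation lemma}
We need polynomials in $z$ whose coefficients have small degree in $y$, and
which take prescribed values of large degree. For instance, if $n=1$, then
$x_1\,z^{r-1}(z-x_2)$ takes the value $(x_1-x_2)\,x_1^r$ at $x_1$, and
vanishes at $x_2$. The general statement is as follows.

\begin{Lemma} \sl
There exists $u\in\C[y]$ of degree at most $\kappa^2$, with $u(p)\neq0$,
which has the following property. Given indices $1\le i\le k$ and
$0\le j\le q$, and a polynomial $F\in\C[s,z]$ of degree at most $r$ in $z$,
there is an $\eta\in\cA[z]$ such that
\[ \deg_z\eta\le r, \qquad \deg_y\eta\le\kappa^2+\kappa, \qquad
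\Lambda_l(\eta)=\begin{cases}
u\,F(x_i)&\text{if $l=j$,}\\ 0&\text{if $l\neq j$.}
\end{cases} \]
\label{lemma.interpolation} \end{Lemma}

\demo Choose a linear form $\ell$ on $\C^n$ such that, at $p$, the
$\ell(x_i)$ are distinct and the $\ell(x_i^{(1)})$ are nonzero. For
$0\le l\le q$, let
\[ b_{il}=\ell(z-x_i)^l\,\prod_{i'\neq i}\ell(z-x_{i'})^{q+1}, \]
which has total degree less than $\kappa$ in $(y,z)$. The matrix
$M_i=(\Lambda_j(b_{il}))_{0\le j,l\le q}$ has entries of degree at most
$\kappa$. By the chain rule it is triangular, with diagonal entries
\[ l!\,\lambda_i\,\ell(x_i^{(1)})^l\,
\prod_{i'\neq i}\ell(x_i-x_{i'})^{q+1}. \]
Hence $u=\prod_i\det M_i$ has degree at most $\kappa^2$, and $u(p)\neq0$.

Now fix $i,j$. By Cramer's rule, there is a $\C[y]$-linear combination $h$
of $b_{i0},\dots,b_{iq}$, of total degree at most $\kappa^2$ in $(y,z)$,
such that $\Lambda_j(h)=u$ and $\Lambda_l(h)=0$ for $l\neq j$. Define
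\[ \widetilde F=\sum_{|\gamma|\le q}\frac{1}{\gamma!}\,
(\partial_z^\gamma F)(z)\,(x_i-z)^\gamma. \]
By Taylor's formula, $\widetilde F-F(x_i)$ vanishes to order $q+1$ at
$z=x_i$. Since $h$ does so at every other $x_{i'}$, we have
\[ \Lambda_l(\widetilde F\,h)=F(x_i)\,\Lambda_l(h)
\qquad\text{for all $l$}. \]
The product $\widetilde F\,h$ has degree at most $\kappa^2+q$ in $y$, and
total degree at most $r+\kappa^2$ in $(y,z)$. It only remains to lower its
degree in $z$.

To this end, let
\[ \Pi_\alpha=\prod_{i'=1}^k(z_\alpha-x_{i'\alpha})^{q+1}
\qquad(1\le\alpha\le n). \]
It is homogeneous of degree $\kappa$ and monic in $z_\alpha$, and all of its
multiples are killed by the $\Lambda_l$. A term of degree greater than
$r\ge n\kappa$ in $z$ must be divisible by some $z_\alpha^\kappa$. Replace
this factor by $z_\alpha^\kappa-\Pi_\alpha$. This lowers the degree of the
term in $z$, and changes neither its total degree nor its images under the
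$\Lambda_l$. Repeat until no such term is left, and call the result $\eta$.
Every term created along the way has degree greater than $r-\kappa$ in $z$,
and therefore degree less than $\kappa^2+\kappa$ in $y$. \qed

\subsection{} \label{section.delta}
For $\eta=\sum_{|\beta|\le r}\eta_\beta\,z^\beta\in\cA[z]$, consider the
derivation
\[ \delta_\eta=\sum_\beta\eta_\beta\,\frac{\partial}{\partial s_\beta},
\qquad\text{which satisfies}\quad \delta_\eta E_j=\Lambda_j(\eta). \]
Let $\cM\subseteq\cA$ be the $\C$-span of all products $a\,F(x_i)$, where
$F$ is as in the lemma and $a\in\C[y]$ has degree at most $q+1$.
By~(\ref{eq.chain}), it contains $E_0$, $\xi^r$, and the first partial
derivatives of the $E_j$ with respect to the variables $y$. The lemma and
the linearity of the $\Lambda_j$ have the following consequence: for any
$c_0,\dots,c_q\in\cM$, there is an $\eta$ such that
\begin{equation}
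\deg_y\eta\le\kappa^2+2\kappa, \qquad\text{and}\qquad
\delta_\eta E_j=u\,c_j\quad\text{for all $j$}.
\label{eq.delta} \end{equation}

\begin{Proposition} \sl
There are finitely many derivations of $\cA[Y]$ which preserve
$\ker\eps_\xi$, raise the degree in $y$ by at most $(\mu+1)^2$, and span
the tangent space at $(p,0)$.
\label{prop.fields} \end{Proposition}

\demo We begin with four families of derivations of $\cA$.
\begin{itemize}
\item[(A)] Let $\tau$ be one of the variables $y$, other than the
$\lambda_0^{(j)}$. Apply~(\ref{eq.delta}) with
$c_j=\partial E_j/\partial\tau$, and let
$A_\tau=u\,\partial/\partial\tau-\delta_\eta$. It kills every $E_j$.

\item[(B)] Let $|\beta|\le r$. If all $\beta_\alpha<\kappa$, put
$\theta_\beta=z^\beta$. Otherwise choose $\alpha$ with
$\beta_\alpha\ge\kappa$, and put
$\theta_\beta=z^\beta\,\Pi_\alpha/z_\alpha^\kappa$. Then
\[ B_\beta=\delta_{\theta_\beta}-\sum_{j=0}^q\Lambda_j(\theta_\beta)\,
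\frac{\partial}{\partial\lambda_0^{(j)}} \]
kills every $E_j$. Here $\Lambda_j(\theta_\beta)$ has degree at most
$n(\kappa-1)+1\le\mu$ in the first case, and is zero in the second.

\item[(C)] For $0\le j\le q$, use~(\ref{eq.delta}) to find a derivation
$C_j$ with $C_jE_j=u\,E_0$, and $C_jE_l=0$ for $l\neq j$.

\item[(D)] In the same way, find $D_j$ with $D_jE_j=u\,\xi^r$, and
$D_jE_l=0$ for $l\neq j$.
\end{itemize}
All of their coefficients have degree at most $\mu^2+2\mu$ in $y$.

We claim that the first three families form a basis of the tangent space
at $p$. They are as many as the variables $(s,y)$, so it suffices to show
that a linear relation between them at $p$ is trivial. Applying the
relation to $E_j$ shows that $C_j$ does not occur, since $u\,E_0$ is
nonzero at $p$. Applying it to $\tau$ then shows that $A_\tau$ does not
occur. Finally, $\theta_\beta$ is the sum of $z^\beta$ and terms of lower
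degree in $z$. Hence the $\theta_\beta$ remain independent at $p$, and no
$B_\beta$ occurs. This proves the claim.

Now let $V$ belong to any of the four families. We can write
$V E_j=\xi^r\,\eps_\xi(\omega_j)$, where each $\omega_j$ is one of $0$,
$u\,Y_0$ and $u$. Extend $V$ to $\cA[Y]$ by $V(Y_j)=0$, and define
\[ \widetilde V=\xi\,V+\sum_{j=0}^q
\big(\xi\,\omega_j-r\,V(\xi)\,Y_j\big)\,\frac{\partial}{\partial Y_j}. \]
The identity $\eps_\xi\circ\widetilde V=\xi\,V\circ\eps_\xi$ is clear on
$\cA$, and holds on each $Y_j$ by the quotient rule. Hence it holds
everywhere, and $\widetilde V$ preserves $\ker\eps_\xi$. Its coefficients
have degree at most $(\mu+1)^2$ in $y$.

If $V$ is of type (A), (B) or (C), then the value of $\widetilde V$ at
$(p,0)$ is $\xi(p)\,V(p)$, with no component in the $Y$-directions. By the
claim, these values span all the $(s,y)$-directions. Modulo those, the
value of $\widetilde D_j$ is $\xi(p)\,u(p)\,\partial/\partial Y_j$. This
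completes the proof. \qed

\begin{Corollary} \sl
Assume that the $s$-co-ordinates of $p$ define a polynomial $\sigma\in U$.
Then there exists $H\in\ker\eps_\xi$ such that
\[ \deg_yH\le10\,\mu^4e, \qquad\text{and}\qquad H(p,0)\neq0. \]
\label{cor.H} \end{Corollary}

\demo By the definition of $U$, the specialisation of $G_\xi$ at $\sigma$ is
a nonzero polynomial in $(y,Y)$, of degree at most $4\mu^2e$. Hence $G_\xi$
has a partial derivative of at most that order which is nonzero at
$(p,0)$. By Lemma~\ref{lemma.span}, we can apply at most $4\mu^2e$ of the
derivations in Proposition~\ref{prop.fields} to $G_\xi$, and get an
$H\in\ker\eps_\xi$ with $H(p,0)\neq0$. Since $\mu\ge2$, its degree in $y$
is at most
\[ 4\mu^2e\,\big(1+(\mu+1)^2\big)\le10\,\mu^4e. \] \qed

\section{The second main theorem} \label{section.SMT}

\subsection{} \label{section.local}
We come to the proof of Theorem~\ref{Theorem.SMT}, with $U$ as in
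\S\ref{section.U}. There is nothing to prove if $r\le L$, so we may assume
$r>L\ge\mu$. Let $g$ be the tuple formed by all the entries of the $f_i$
and all the $\lambda_i$, and write $d=10\,\mu^4e$. Substitute the
coefficients of $\sigma$ for $s$, and the entries of $g^{[q]}$ for $y$. Then
$E_j$ becomes $\Phi^{(j)}$, and each $\xi$ becomes a meromorphic function.
Discard those $\xi$ which become identically zero.

By the hypotheses of the theorem, for $t_0$ outside a discrete subset of
$\C$, the point $p=(\sigma,g^{[q]}(t_0))$ is admissible and all the
remaining $\xi$ are nonzero at $p$. Fix such a $t_0$. For each $\xi$,
Corollary~\ref{cor.H} gives a polynomial $H=\sum_\gamma H_\gamma\,Y^\gamma$,
and hence an identity of meromorphic functions
\begin{equation}
H_0+\sum_{\gamma\neq0}H_\gamma\,\prod_{j=0}^q
\Big(\frac{\Phi^{(j)}}{\xi^r}\Big)^{\gamma_j}=0.
\label{eq.ODE} \end{equation}
The $H_\gamma$ are polynomials of degree at most $d$ in the entries of
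$g^{[q]}$. Moreover $H_0\not\equiv0$, because $H_0(t_0)=H(p,0)$.

Write $M=\max_{0\le j\le q}|\Phi^{(j)}|$. At every place we have
\[ |H_0|\ \le\ K\,\|g^{[q]}\|^d\,\min\big(1,\ M/|\xi|^r\big), \]
where $K$ is a fixed constant at the ordinary places, and $K=1$ at the
ultrametric ones. Indeed, this follows from~(\ref{eq.ODE}) if
$M\le|\xi|^r$, and from the bound on the degree of $H_0$ otherwise. In
other words, the function
\[ w_\xi=\log K+d\,\log\|g^{[q]}\|-\log|H_0| \]
is nonnegative, and satisfies $r\log|\xi|\le\log M+w_\xi$. Since $\|f\|$ is
the largest of the $|\xi|$, we get
\begin{equation}
r\,\log\|f\|\ \le\ \log M+\sum_\xi w_\xi.
\label{eq.local} \end{equation}

\subsection{}
Apply $I_\rho$ to~(\ref{eq.local}). There are at most $m+1$ terms in the
sum. By Jensen's formula and Lemma~\ref{lemma.derivatives},
\[ r\,T_f(\rho)\ \le\ N_q(\rho,\Phi)
+\big(q+(m+1)(q+1)\,d+o(1)\big)\,T_g(\rho) \]
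outside a set of finite measure. Now $T_g\le T_f+T_\lambda$, and
\begin{equation}
q+(m+1)(q+1)\,d\ \le\ q+20\,\mu^5e\ <\ L.
\label{eq.L} \end{equation}
Theorem~\ref{Theorem.SMT} follows. \qed

\section{Three applications} \label{section.applications}

\subsection{Hypersurfaces with separated variables}
Let $n=1$, and choose $q,e$ as in~(\ref{choice.log}). If the constant $c$ in
Theorem~\ref{Theorem.indep} is large enough, then $r>L$. The same $q,e$
satisfy~(\ref{eq.qe}) for every smaller value of $k$, and give a smaller
$L$. Take $\sigma$ of degree $r$ in the intersection of the resulting $k$
open sets.

Suppose that $\lambda_0+\sum\lambda_i\,\sigma(f_i)=0$ is a nontrivial
relation with constant coefficients. Some $\lambda_i$ with $i\ge1$ must be
nonzero, and after omitting terms we may assume that all of them are.
Replace $\lambda_0$ by $\lambda_0+1$. Then $\Phi=1$ has no zeros, so
Theorem~\ref{Theorem.SMT} shows that $T_f$ is bounded outside a set of
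finite measure. This is impossible, which proves
Theorem~\ref{Theorem.indep}. \qed

\begin{Corollary} \sl
Let $\sigma$ be as above, and let $\lambda_0,\dots,\lambda_k$ be complex
numbers with $\lambda_1\cdots\lambda_k\neq0$. Meromorphic functions
$f_1,\dots,f_k$ satisfy~(\ref{eq.Y}), if and only if
\begin{itemize}
\item for each nonconstant function $\varphi$, the sum of the $\lambda_i$
with $f_i=\varphi$ is zero; and
\item $\lambda_0+\sum\lambda_i\,\sigma(f_i)=0$, where the sum is over the
constant $f_i$.
\end{itemize}
\end{Corollary}

\demo Collect equal terms, and apply Theorem~\ref{Theorem.indep}. \qed

\medskip

Thus a nonconstant entire curve on the projective closure of~(\ref{eq.Y})
lies either at infinity, or in one of the hyperplanes $x_i=x_j$. For
$k\ge3$ this closure is irreducible of degree $r$, since its section at
infinity is a smooth Fermat hypersurface of positive dimension. Hence these
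hyperplanes cut out a proper subvariety, as the Green--Griffiths--Lang
conjecture requires.

\subsection{Cancellation between polynomials}
Keep the same $\sigma$ and $\lambda_i$, and let $f_1,\dots,f_k$ be distinct
nonconstant polynomials in $t$. Then $T_f(\rho)\sim(\max_i\deg f_i)\log\rho$,
and Theorem~\ref{Theorem.SMT} gives
\[ \deg\Big(\lambda_0+\sum_{i=1}^k\lambda_i\,\sigma(f_i)\Big)
\ \ge\ (r-L)\,\max_i\,\deg f_i. \]
That is to say, only a fraction $O_k(\log^6r/r)$ of the degree can be lost
by cancellation, however large the degrees of the $f_i$ may be. Some loss
is unavoidable: the $(k-1)$-st finite difference of $\sigma$ is a
combination of $\sigma(t),\dots,\sigma(t+k-1)$, and has degree $r-k+1$.

\subsection{The defect along a general hypersurface}
\label{section.hypersurface}
Now let $k=1$, so that $m=n$. Let $D=\{F=0\}\subset\P^n$ be a hypersurface
of degree $r$, and let $\varphi=[\varphi_0:\dots:\varphi_n]$, where the
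$\varphi_j$ are entire functions without a common zero. Denote the
characteristic function of this curve by $T_\varphi$.

\begin{Corollary} \sl
Assume that $r>L$, and that $D$ is general. Then every nonconstant
$\varphi$ satisfies $F(\varphi)\not\equiv0$, and
\[ (r-L)\,T_\varphi(\rho)\ \le\ N_q(\rho,F(\varphi))+O(1) \]
outside a set of finite measure. In particular, its defect along $D$ is at
most $L/r$.
\end{Corollary}

\demo We require that each of the $n+1$ dehomogenisations of $F$ should lie
in $U$. By symmetry, assume $\varphi_0\not\equiv0$. Let $\sigma=F(1,z)$ and
$f_1=(\varphi_1/\varphi_0,\dots,\varphi_n/\varphi_0)$, so that
$T_f=T_\varphi+O(1)$. If $\sigma(f_1)$ were identically zero, then
Theorem~\ref{Theorem.SMT} would fail for $\Phi=1+\sigma(f_1)$. Hence we may
apply it to $\Phi=F(\varphi)/\varphi_0^r$, whose order at any point is at
most that of $F(\varphi)$. \qed

\medskip

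With the choice~(\ref{choice.log}), the defect is $O(n^{11}\log^6r/r)$. The
qualitative part of the corollary, that neither $D$ nor its complement
contains a nonconstant entire curve for large $r$, is known
from~\cite{Brotbek,BD,Siu}.

\section{Function fields} \label{section.ff}

\subsection{}
The inequality~(\ref{eq.local}) is local, so it can equally well be summed
over a compact Riemann surface $X$ of genus $\fg$. Here there are only the
ultrametric places $P\in X$. For a tuple $g$ of meromorphic functions on
$X$, define its height to be $h(g)=\sum_P\log\|g\|_P$. Let $n_q(\Phi)$ be
the number of zeros of $\Phi$, with multiplicities truncated at $q$.

\begin{Theorem} \sl
Let $\sigma\in U$. Assume that the $f_i$ and $\lambda_i$ are meromorphic on
$X$, and otherwise satisfy the hypotheses of Theorem~\ref{Theorem.SMT}.
Then
\[ (r-5L)\,h(f)\ \le\ n_q(\Phi)+5L\,\big(h(\lambda)+\fg\big). \]
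\label{Theorem.ff} \end{Theorem}

\demo We may assume $r>5L$. Let $g=(f,\lambda)$. Choose a nonconstant entry
$\tau$ of $f$, and take all derivatives with respect to $\tau$. The argument
of \S\ref{section.local} applies without change, and
gives~(\ref{eq.local}) at every point of $X$.

Write $a_P=\log\|g\|_P$ and $b_P=\max(0,\ord_Pd\tau)$. The differential
$d\tau$ has at most $2\,h(g)$ poles counted with multiplicity, so
$\sum b_P\le2\fg+2\,h(g)$. Therefore
\[ \sum_P(a_P+2\,b_P)\le5\,(h(g)+\fg). \]
If $a_P=b_P=0$, then $d/d\tau$ preserves the local ring at $P$, and lowers
orders by at most one. In this case $\log\|g^{[q]}\|=0$, and
$\log M-\log|\Phi|\le\min(q,\ord_P\Phi)$. At any other point, $d/d\tau$
lowers orders by at most $b_P+1\le a_P+2\,b_P$, and so
\[ \log\|g^{[q]}\|\le(q+1)(a_P+2\,b_P), \qquad
\log M-\log|\Phi|\le q\,(a_P+2\,b_P). \]
Now sum~(\ref{eq.local}) over $X$. The sums of $\log|\Phi|$ and of each
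$\log|H_0|$ are zero. Using~(\ref{eq.L}), we get
\[ r\,h(f)\le n_q(\Phi)+5L\,(h(g)+\fg). \]
The result follows, since $h(g)\le h(f)+h(\lambda)$. \qed

\subsection{}
Assume $r>5L$, and regard~(\ref{eq.Y}) as an equation with coefficients in
the field $\C(X)$, where $\lambda_1\cdots\lambda_k\neq0$. Replacing
$\lambda_0$ by $\lambda_0+1$ as before, we see that every solution in
pairwise distinct nonconstant $f_i$ satisfies
\[ h(f)\ \le\ \frac{5L}{r-5L}\,\big(h(\lambda)+\fg\big). \]
This is a height bound of the kind predicted by Lang~\cite{Lang}, and it is
uniform in the curve as well as in the coefficients.

It would be interesting to know whether $L$ can be replaced in
Theorems~\ref{Theorem.SMT} and~\ref{Theorem.ff} by a constant depending only
on $k$ and $n$. The present method cannot achieve this, since
condition~(\ref{eq.qe}) forces $q+e$ to grow with $r$.

\end{document}
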